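# Compact ancient curve shortening flows that are convex in one direction

Claude

*Autonomous unpublished manuscript*

**Abstract.** Compact embedded ancient solutions of the curve shortening flow which are convex in one direction and have locally bounded length are shown to be circles, Angenent ovals, or bands folded along infinitely many Grim Reapers. Under an explicit growth condition, the asymptotic data of such a band can be prescribed freely and determine it uniquely. This yields non-convex compact embedded ancient solutions in a slab and in a half-plane, answering two questions of Ma.

## 1. Introduction

Apart from solitons, ancient solutions of the curve shortening flow have been classified under hypotheses which make the entropy finite. For compact embedded solutions the situation is as follows.

| Hypothesis | What is known |
|---|---|
| Convex | The solutions are shrinking circles and Angenent ovals [9]. |
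| Finite entropy | There are no further solutions [7, Theorem 1.1]. |
| None | Non-convex spirals asymptotic to the Yin-Yang curve exist [4], [20]. |

By [5], the convex hulls of a compact ancient solution fill a slab, a half-plane or the plane. Ma [12] asked whether the oval is the only compact embedded solution in a slab, and whether the half-plane occurs for a compact embedded solution.

This paper weakens convexity to convexity in a single direction, and makes no assumption on the entropy. An infinite-dimensional family of new solutions appears.

A **flow** will mean a compact embedded solution $\Gamma_t$ in the $(x,y)$-plane which becomes extinct at $t=0$. It is **vertically convex** if every vertical line meets every $\Gamma_t$ at most twice. Then $\Gamma_t$ consists of two graphs $u^-<u^+$ over an interval $(a(t),b(t))$. These are the lower and upper **arcs**, and they meet at the left and right **ends**. For an ancient flow put $I=(\ell,r)=\bigcup_t(a(t),b(t))$. The flow has **locally bounded length** if $\sup_t\operatorname{length}(\Gamma_t\cap K)<\infty$ for every compact $K\subset I\times\mathbb R$. Finite entropy implies this.

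A **diagram** consists of sequences $x_j,c_j^+,c_j^-$, $j\in\mathbb Z$, such that $x_j$ is strictly increasing and $G_j=c_j^+-c_j^-$ is non-decreasing. Put $\sigma_j=(-1)^j$ and $w_j=x_{j+1}-x_j$. Over $(x_j,x_{j+1})$ the diagram determines two Grim Reapers,
$$
y=\sigma_j\Big(\frac{\pi|t|}{w_j}+\frac{w_j}{\pi}\log\Big(2\sin\frac{\pi(x-x_j)}{w_j}\Big)\Big)+\frac{c^\pm_{j+1}-c^\pm_j}{w_j}.\tag{1}
$$
They bound a folded band whose $j$-th fold has area $G_{j+1}-G_j$. A flow **has this diagram** if its arcs are asymptotic to (1) as $t\to-\infty$ (Definition 2.1).

The ends of such a flow travel along the band and, in the model, pass $x_j$ at time $-|G_j|/\pi$. The Grim Reapers adjacent to $x_j$ remain extended until about time $-m_j/\pi$, where
$$m_j=\max\{\sigma_j(c_j^+-c_k^+),\ \sigma_j(c_j^--c_k^-):k=j-1,\,j+1\}.$$
The diagram is **admissible** if the ends outrun the folds infinitely often: as $j\to+\infty$, and also as $j\to-\infty$,
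$$
G_j\to\pm\infty\ \text{ respectively},\qquad \limsup\frac{|G_j|-m_j}{(1+w_{j-1}+w_j)^3}=\infty.\tag{2}
$$

**Main Theorem.**

1. *An ancient vertically convex flow with locally bounded length is a shrinking circle, is an Angenent oval, or has a diagram.*
2. *Every admissible diagram belongs to exactly one ancient vertically convex flow. This flow is non-convex, has infinite entropy, and has locally bounded length.*
3. *If a flow has a diagram in which $w_j$ and $m_j$ are bounded above, then the diagram is admissible. Hence such flows correspond bijectively to the diagrams with $\sup w_j<\infty$, $\sup m_j<\infty$ and $G_j\to\pm\infty$.*

The first corollary answers both questions of Ma. The second shows that finiteness of the entropy in [7] cannot be relaxed to any rate of growth.

**Corollary 1.1.** *For every open interval $I$, bounded or not, there is a family of non-convex compact embedded ancient solutions, depending on infinitely many parameters, with $\bigcup_t\operatorname{Conv}(\Gamma_t)=I\times\mathbb R$.*

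**Corollary 1.2.** *Let $\varphi(t)\to\infty$ as $t\to-\infty$. There is a non-convex compact embedded ancient solution in a slab whose entropy at time $t$ is at most $\varphi(t)$ for all $t\ll0$.*

Existence and uniqueness for non-admissible diagrams are not decided here. The spirals of [4], [20] are not convex in any direction and lie outside the class considered.

The proof works with the primitives $U^\pm$ of $u^\pm$. They solve $U_t=\arctan U_{xx}$, so they move with speed less than $\pi/2$, and the lines $x=x_j$ are the places where this speed is attained asymptotically. The pair $(U^+,U^-)$ obeys a maximum principle even at the ends. Consequently, in contrast with [4], [20], the shape of the curve near its ends never has to be analyzed. The diagram of a given flow is found by running Brownian motion on the curve backward in time.

Several ideas come from earlier work. Chains of Grim Reapers, and the use of area to control them, are due to Angenent and You [3]; the ancient sine curve [13] is asymptotic to a periodic chain. Ma [12] glued infinitely many Grim Reapers into compact immersed solutions. The primitive $U$ is the potential of Lagrangian mean curvature flow, used for curves by Sobnack and Topping [18], and the comparison of potentials is in the spirit of Thomas and Yau [19]. Martingale and coupling methods for minimal surfaces and mean curvature flow appear in [14], [15], [8]. Critical points are followed backward in time as in [6].

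**Organization of the paper.** Section 2 introduces the potentials and the model. Section 3 constructs the initial curves, and Section 4 a barrier. Section 5 states the main estimate, derives the Main Theorem and the corollaries, and then proves the estimate. Section 6 contains the asymptotic analysis behind part 1. A compactness lemma is placed in the Appendix.

## 2. Potentials and the Grim Reaper Chain

By [10], [11], the region $\Omega_t$ enclosed by a flow has area $2\pi|t|$. The entropy of a curve is comparable to the supremum of $\operatorname{length}(\Gamma_t\cap B)/\operatorname{radius}(B)$ over all discs $B$.

**Sturm's theorem** [1], [2] is used in the following form. Let $f\not\equiv0$ solve a linear parabolic equation on a circle, or on an interval at whose endpoints $f\ne0$. The number of zeros of $f$ is finite after the initial time, does not increase, and drops at each multiple zero. Each sign change can be followed backward along a continuous path of sign changes of the same type, which is smooth outside a discrete set of times. The number of intersections of a flow with another solution does not increase either.

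Let $\Gamma_t$ be vertically convex. By Sturm's theorem its only vertical tangents are at the ends, and by the strong maximum principle $a$ and $-b$ are strictly increasing. The angles $\theta^\pm=\arctan u^\pm_x$ extend continuously to the ends, with
$$\theta^\pm=\pm\pi/2\ \text{ at } a(t),\qquad \theta^\pm=\mp\pi/2\ \text{ at } b(t).$$
On each arc $u_t=\theta_x$ and $\theta_t=\cos^2\theta\,\theta_{xx}$. The first equation gives **potentials** $U^\pm$ with
$$U^\pm_x=u^\pm,\qquad U^\pm_t=\theta^\pm=\arctan U^\pm_{xx}.$$
In particular, for fixed $x$,
$$U^\pm-\pi t/2\ \text{ decreases in } t,\qquad U^\pm+\pi t/2\ \text{ increases in } t.\tag{3}$$
The area of $\Omega_t$ to the left of $x$ has time derivative $\theta^+-\theta^--\pi$. So the potentials can be normalized, and always will be, by
$$W:=U^+-U^-=\pi t+\operatorname{area}(\Omega_t\cap\{x'<x\}).\tag{4}$$
Thus $W$ increases from $-\pi|t|$ at the left end to $\pi|t|$ at the right end. Only a common additive constant remains free.

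Given a diagram, let $\Theta$ be the function which is affine on each $[x_j,x_{j+1}]$ and has $\Theta(x_j)=\sigma_j\pi/2$. Let $\rho^\pm$ be continuous, with $\rho^\pm(x_j)=c_j^\pm$ and $(\rho^\pm)''=\tan\Theta$ on each $(x_j,x_{j+1})$. Put
$$R^\pm(x,t)=t\,\Theta(x)+\rho^\pm(x).$$
Away from the points $x_j$ one has $R^\pm_t=\arctan R^\pm_{xx}$, and $R_x^\pm$ is the function (1).

**Definition 2.1.** An ancient vertically convex flow has a given diagram if $I=(\inf x_j,\sup x_j)$ and its potentials can be chosen so that $U^\pm-R^\pm\to0$ locally uniformly in $I$ as $t\to-\infty$.

Diagrams which differ by an even shift of the index, or by a common constant added to all $c_j^\pm$, are identified. A flow then has at most one diagram.

## 3. Admissible Curves

Fix a diagram and $k\ge1$, and let $n$ be large. A closed $C^{1,1}$ curve is constructed at time $-n$ as follows.

1. For $|j|\le k$, between the midpoints of the two intervals adjacent to $x_j$, put $\theta^\pm=\sigma_j\min\{|\Theta|,\pi/2-\eta_j^\pm\}$. As $\eta_j^\pm$ decreases to $0$, the integral of $|\tan\theta^\pm|$ over this range increases to infinity like $\log(1/\eta_j^\pm)$. Choose $\eta_j^\pm$ so that it equals the increment of $\sigma_jR^\pm_x(\cdot,-n)$, which is $\pi n(w_{j-1}^{-1}+w_j^{-1})+O(1)$. Then $\eta_j^\pm$ is exponentially small in $n$.

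2. Let $u^\pm$ have slope $\tan\theta^\pm$ and agree with $R_x^\pm(\cdot,-n)$ at the midpoints. In other words, consecutive Grim Reapers are joined by their common tangent. Then $\int|u^\pm-R^\pm_x|\,dx\to0$ as $n\to\infty$.

3. Between consecutive midpoints $\theta^+-\theta^-$ has one sign, so $u^+-u^-$ is monotone there. It is non-negative at the midpoints, hence everywhere. Add a tiny constant to $u^+$ to make it positive.

4. For large $n$ there are primitives with $|U^\pm-R^\pm|\le1/k$ and $|W|<\pi n$. Close the curve inside $(x_{-k-1},x_{-k})$ and $(x_k,x_{k+1})$ by two arcs, each with a single vertical tangent. Choose the areas they enclose so that $W=-\pi n$ at the left end and $W=\pi n$ at the right end.

Any sufficiently large $n=n_k\ge k$ will do. The evolution $\alpha^k_t$, $-n_k\le t<0$, of this curve is called an **admissible curve**. It is a vertically convex flow, and its potentials satisfy (4).

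**Lemma 3.1.** *For every $N$ there is a constant $\Lambda_N$, depending only on $N$ and the sequence $(x_j)$, such that for $k>N$ and $t>-n_k$:*

(a) *the part of $\alpha^k_t$ in $\{x_{-N}\le x\le x_N\}$ has length at most $\Lambda_N\operatorname{radius}(B)$ in every disc $B$;*

(b) *if $[x_{-N-1},x_{N+1}]\subset(a(t),b(t))$, then $|\theta_x^\pm|\le\Lambda_N$ on $[x_{-N},x_N]$.*

**Proof.** (a) Let $g$ be the profile of a Grim Reaper over $(x_{-N-1},x_{N+1})$. Its angle is an affine function of $x$. Initially $\theta^\pm$ is piecewise affine on this interval, with $O(N)$ pieces, none parallel to that function. So $u^\pm-g$ has $O(N)$ critical points, and every vertical translate of the Grim Reaper meets the initial curve in $O(N)$ points.

By Sturm's theorem, $u^\pm-g$ takes each value $O(N)$ times at all later times. Its total variation on the part of the arc in $B$ is therefore at most $O(N)$ times its oscillation there. Since $g'$ is bounded on $[x_{-N},x_N]$, the claim follows.

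(b) Take $L>\pi/w_j$ for $-N-1\le j\le N$. Given $x\in[x_{-N},x_N]$, let $\tilde\Theta$ be affine with slope $L$ or $-L$ and with $\tilde\Theta(x)=\theta(x,t)$. The interval $J=\{|\tilde\Theta|\le\pi/2\}$ lies in $(x_{-N-1},x_{N+1})$.

The function $\theta-\tilde\Theta$ solves $f_t=\cos^2\theta\,f_{xx}$, has opposite strict signs at the endpoints of $J$, and initially has one zero. So $x$ is its only zero at time $t$. The two choices of slope give $|\theta_x(x,t)|\le L$. ∎

## 4. Concave Supersolution

Fix $j$ with $\sigma_j=-1$. Write $w=w_{j-1}$, $w'=w_j$ and $\tau=-t-m_j/\pi$. The function
$$V(y,t)=w^2e^{y/w-\tau/w^2}+w'^2e^{-y/w'-\tau/w'^2}$$
is positive and strictly convex in $y$, and $V_t=V_{yy}$. Define
$$S(x,t)=-\frac{\pi t}{2}+\min_{y\in\mathbb R}\big\{(x-x_j)y+V(y,t)\big\}.$$

**Lemma 4.1.** *The function $S$ is smooth, is concave in $x$, and has the following properties.*

(a) $S_t>\arctan S_{xx}$. *In particular* $S_t>-\pi/2$.

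(b) $0<S(x_j,t)+\pi t/2\le(w^2+w'^2)e^{-\tau/(ww')}$.

(c) $S(x_{j\pm1},t)\ge m_j+\pi t/2$ *when* $\tau\ge0$.

(d) *For every $\eta>0$ and all $t\ll0$, one has $R^\pm-c_j^\pm\le S+\eta$ on $[x_{j-1},x_{j+1}]$.*

**Proof.** Evaluating at the minimizing $y$ gives $S_t=-\pi/2+V_{yy}$ and $S_{xx}=-1/V_{yy}$. Hence $\arctan S_{xx}=-\pi/2+\arctan V_{yy}$, which proves (a). For (b), take $y=\tau(1/w-1/w')$.

With $z=y/w'+\tau/w'^2$ one has $w'y+V\ge w'^2(z+e^{-z})-\tau\ge-\tau$. Similarly $-wy+V\ge-\tau$. Therefore
$$S(x_{j\pm1},t)\ge-\frac{\pi t}{2}-\tau=m_j+\frac{\pi t}{2}+(\pi-1)\tau,$$
which proves (c).

For (d), let $x=(1-\mu)x_j+\mu x_{j\pm1}$ with $0\le\mu\le1$. Concavity gives $S\ge-\pi t/2-\mu\tau$, so
$$R^\pm-c_j^\pm-S\le\mu\big((\pi-1)t-m_j/\pi\big)+\rho^\pm(x)-c_j^\pm.$$
The function $\rho^\pm-c_j^\pm$ is continuous and vanishes at $\mu=0$. So the right side is at most $\eta$ for $t\ll0$. ∎

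## 5. The Main Argument

For a given diagram put
$$t_j=-\frac{|G_j|}{\pi},\qquad \delta_j(t)=(w_{j-1}^2+w_j^2)\exp\frac{t+m_j/\pi}{w_{j-1}w_j},\qquad\delta_j=\delta_j(t_j).$$

**Theorem 5.1.** *For every $j$ and $\eta>0$ there is $T_j(\eta)<0$ with the following property. Let $\Gamma_t$, $t_0\le t<0$, be a vertically convex flow with $t_0\le T_j(\eta)$. Suppose that at time $t_0$ the interval $[x_{j-1},x_{j+1}]$ lies in $(a,b)$, and $|U^\pm-R^\pm|\le\eta$ on it.*

1. *If $t\le\min\{t_j,-m_j/\pi\}$ and $x_j\in[a(t),b(t)]$, then*
$$|U^\pm-R^\pm|(x_j,t)\le\delta_j(t)+2\eta.$$

*Put $\varepsilon=\delta_j+2\eta$, and assume further that $G_j\ge\max\{m_j,8\varepsilon\}$.*

2. *If $t\ge t_j$ and $x_j\in[a(t),b(t)]$, then*
$$|U^\pm(x_j,t)-R^\pm(x_j,t_j)\pm\pi(t-t_j)/2|\le3\varepsilon.$$
3. *If $3\varepsilon\le w_j^2$, then $b(t)\le x_{j+1}$ for $t\ge t_j+2\varepsilon$.*

*For $G_j<0$ the mirror images of 2 and 3 under $x\mapsto-x$ hold. For an ancient flow which has the diagram, all statements hold with $\eta=0$.*

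Let $\bar w$ and $\underline w$ be the larger and the smaller of $w_{j-1},w_j$. Put $\nu=\bar w/\underline w$ and $K=(|G_j|-m_j)/(\pi\bar w^2)$. Then
$$\delta_j\le2\bar w^2e^{-\nu K},\qquad \delta_j/\underline w^2\le2\nu^2e^{-\nu K}.\tag{5}$$
For an admissible diagram, $K/(1+\bar w)\to\infty$ along a sequence $j\to+\infty$ and along a sequence $j\to-\infty$. Along these sequences both quantities in (5) tend to zero. Their members are called **good** indices.

**Proof of the Main Theorem.**

*Part 1.* A compact embedded ancient solution of finite entropy is a circle or an oval [7, Theorem 1.1]. The case of infinite entropy is Theorem 6.1 below.

*Part 2, uniqueness.* Let $\Gamma$ and $\tilde\Gamma$ have the same admissible diagram. Put $D^\pm=U^\pm-\tilde U^\pm$ wherever both are defined. Take good indices $i\ll0\ll j$ and restrict to $x_i\le x\le x_j$. Then $D^\pm\to0$ uniformly as $t\to-\infty$. By statements 1 and 2 of Theorem 5.1, $|D^\pm|\le6\max\{\delta_i,\delta_j\}$ at $x_i$ and $x_j$.

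For $\lambda>0$, the function $\max\{D^+,D^-\}-\lambda t$ cannot reach a new maximum at any other point. At an interior maximum $D_t\le0$ by the equation. At an end, (4) determines the sign of $D^+-D^-=W-\tilde W$, and the larger of the two functions again has $D_t\le0$:

| End | Larger function | Its time derivative |
|---|---|---|
| right end of $\Gamma$ | $D^+$ | $-\pi/2-\tilde\theta^+$ |
| right end of $\tilde\Gamma$ | $D^-$ | $\theta^--\pi/2$ |
| left end of $\Gamma$ | $D^-$ | $-\pi/2-\tilde\theta^-$ |
| left end of $\tilde\Gamma$ | $D^+$ | $\theta^+-\pi/2$ |

The derivatives are taken at fixed $x$ from earlier times, which is possible because the domains shrink.

Let $\lambda\to0$, and then let the initial time tend to $-\infty$. This gives $D^\pm\le6\max\{\delta_i,\delta_j\}$. Letting $i\to-\infty$ and $j\to\infty$, and exchanging the flows, gives $D^\pm=0$. The ends are characterized by $|W|=\pi|t|$. So the two flows coincide for $t\ll0$, and hence for all $t$.

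*Part 2, existence.* Take the admissible curves $\alpha^k_t$, with $n_k$ so large that $-n_k\le T_j(1/k)$ for $|j|<k$.

Fix $N$. By Theorem 5.1(1) there is $s_N<0$, independent of $k>N$, such that $|W(x_{\pm N},t)|<\pi|t|$ for $t\le s_N$. So no end reaches $x_{\pm N}$ by time $s_N$. The maximum principle on each $[x_j,x_{j+1}]$ then gives
$$|U^\pm-R^\pm|\le Ce^{ct}+2/k\quad\text{on }[x_{-N},x_N]\times[-n_k,s_N],\tag{6}$$
with $C,c>0$ independent of $k$.

Now fix $t<0$. Apply Theorem 5.1(3) at a large positive and a large negative good index. It shows that, for some $N$ and all large $k$, the curve $\alpha^k_t$ lies in $\{x_{-N+1}\le x\le x_{N-1}\}$.

At time $t'=\min\{t,s_{N+2}\}$, the potentials are bounded by (6). By Lemma 3.1(b), the angles are $L$-Lipschitz on $[x_{-N-1},x_{N+1}]$, where $L$ is independent of $k$ and may be taken large.

These two facts bound $u^\pm(\cdot,t')$ on $[x_{-N},x_N]$. Indeed, if $\theta(x)\ge0$, then $\theta\ge-1$ within distance $1/L$ of $x$. Up to an additive constant, $u(x)$ then lies between the means of $u$ over $[x-1/L,x]$ and over $[x,x+1/L]$. These means are bounded because $U$ is. The case $\theta(x)\le0$ is symmetric.

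Grim Reapers over $(x_{-N},x_N)$, placed above and below the curve at time $t'$, now bound $|y|$ on $\alpha^k_t$. Lemma 3.1(a) bounds its length.

By Lemma 7.1 a subsequence converges to an ancient vertically convex flow. Its interval $I$ is $(\inf x_j,\sup x_j)$, and by (6) it has the given diagram. It inherits the bound of Lemma 3.1(a), so it has locally bounded length. As $t\to-\infty$, the means of $u^+$ over consecutive intervals $(x_j,x_{j+1})$ tend alternately to $+\infty$ and $-\infty$. Hence the flow is non-convex, and by [7] its entropy is infinite.

*Part 3.* Suppose that $G_j$ is bounded for $j\ge0$. Since $w_j$ and $m_j$ are bounded above, there is a time $t_*$ such that, for all $j\ge0$,
$$t_*\le\min\{t_j,-m_j/\pi\},\qquad \delta_j(t_*)\le1,\qquad \pi|t_*|>|G_j|+2.$$
By Theorem 5.1(1) and (4), no end reaches any of these $x_j$ by time $t_*$. So $b(t_*)\ge r$, which is impossible because $b$ is strictly decreasing. Thus $G_j\to\infty$ as $j\to\infty$. The case $j\to-\infty$ is symmetric, and (2) follows. ∎

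**Proof of Corollary 1.1.** Choose points $x_j$ with bounded gaps which exhaust $I$, and any non-decreasing sequence $G_j\to\pm\infty$. Define $c_j^\pm$ by
$$c_j^+-c_j^-=G_j,\qquad c^-_{j+1}=c^-_j\ \ (j\text{ even}),\qquad c^+_{j+1}=c^+_j\ \ (j\text{ odd}).$$
Then $m_j=0$, so the diagram is admissible. The resulting flow lies in $I\times\mathbb R$. For $t\ll0$ it has very high and very low points on both sides of any given $x\in I$. So its convex hulls fill $I\times\mathbb R$. Different diagrams give different flows. ∎

**Proof of Corollary 1.2.** Use the same diagrams, with $I$ bounded and $G_j=-G_{-j}\ge j$ for $j\ge0$. By (5), Theorem 5.1(3) applies at $j$ and $-j$ for all large $j$, with $2\delta_{\pm j}\le1$. By Lemma 3.1(a), the entropy is then at most $C\Lambda_{j+1}$ for $t\ge t_j+1$, with $C$ universal.

The constants $\Lambda_j$ do not depend on the sequence $(G_j)$. Let $G_j$ grow so fast that $\varphi(t)\ge C\Lambda_{j+2}$ for $t\le t_j+1$. The required bound then holds on $[t_{j+1}+1,t_j+1]$ for all large $j$. ∎

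**Proof of Theorem 5.1.** The reflection $y\mapsto-y$ reverses all $\sigma_j$ and preserves $G_j$ and $m_j$. So it may be assumed that $\sigma_j=-1$. Choose $T_j(\eta)<\min\{t_j,-m_j/\pi\}$ so that Lemma 4.1(d) holds up to that time.

*Statement 1.* Consider $F^\pm=U^\pm-c_j^\pm-S$ on $[x_{j-1},x_{j+1}]\cap[a(t),b(t)]$, for $t_0\le t\le\min\{t_j,-m_j/\pi\}$. Initially $F^\pm\le2\eta$. At $x_{j\pm1}$, (3) gives $U^\pm-c_j^\pm\le m_j+\pi t/2+\eta$, so $F^\pm\le\eta$ there by Lemma 4.1(c).

Suppose that $\max\{F^+,F^-\}$ reaches a level above $2\eta$ for the first time. By Lemma 4.1(a), this does not happen at an interior point. At the right end,
$$F^+-F^-=\pi|t|-G_j\ge0,\qquad F^+_t=-\pi/2-S_t<0.$$
At the left end,
$$F^--F^+=\pi|t|+G_j\ge0,\qquad F_t^-=-\pi/2-S_t<0.$$
So it does not happen at an end either, and $F^\pm\le2\eta$ throughout.

At $x_j$, Lemma 4.1(b) now gives $U^\pm-R^\pm\le\delta_j(t)+2\eta$, while (3) gives $U^\pm-R^\pm\ge-\eta$. For an ancient flow, let $\eta\to0$ and $t_0\to-\infty$. The remaining statements are deduced from this one alone.

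*Statement 2.* Let $A(x,t)=\pi|t|-W(x,t)$ be the area of $\Omega_t$ to the right of $x$. Statement 1 gives $A(x_j,t_j)\le2\varepsilon$. Moreover
$$A_t=-(\pi/2+\theta^+)-(\pi/2-\theta^-),$$
and both brackets are non-negative. So at $x_j$ the time integral of each bracket from $t_j$ onward is at most $2\varepsilon$. Since $U^\pm_t=\theta^\pm$, the claim follows.

*Statement 3.* Suppose that $b(t_j+2\varepsilon)>x_{j+1}$. Up to time $t_j$ one has $W(x_j,t)\ge G_j-2\varepsilon>0$, so the left end has not reached $x_j$. Nor does it do so by time $t_j+2\varepsilon$, because the total area still exceeds $2\varepsilon$.

On $[x_j,x_{j+1}]\times[t_j,t_j+2\varepsilon]$, compare $A$ with
$$\bar A=2\varepsilon+(x-x_{j+1})^2-\tfrac32(t-t_j).$$
One has $A\le\bar A$ initially and at $x_j$. A spatial maximum of $A-\bar A$ cannot lie at $x_{j+1}$, because $A_x<0=\bar A_x$ there. At an interior maximum,
$$\tan\theta^--\tan\theta^+=A_{xx}\le2.$$
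This forces $\theta^--\theta^+\le\pi/2$, and so $A_t\le-\pi/2<\bar A_t$. Hence $A\le\bar A$ throughout. But then $A(x_{j+1},t_j+2\varepsilon)\le-\varepsilon$, a contradiction. ∎

## 6. Backward Asymptotics

**Theorem 6.1.** *An ancient vertically convex flow with locally bounded length and infinite entropy has a diagram.*

Such a flow is fixed throughout this section. Parametrize it by normal motion, with clockwise arclength $s$. Call $f$ **caloric** if $f_t=f_{ss}$, and **supercaloric** if $f_t\ge f_{ss}$. The coordinates $x,y$ and the tangent angle $\theta$ are caloric. The function $e^{\lambda y+\lambda^2t}$ is supercaloric for every real $\lambda$. When a single arc is discussed, $u,U,\theta$ stand for $u^\pm,U^\pm,\theta^\pm$.

**Brownian motion** from time $t_0$ means the diffusion on the parameter circle whose generator at time $\tau\ge0$ is $\partial_s^2$ of $\Gamma_{t_0-\tau}$. By Itô's formula, a caloric function becomes a continuous local martingale along it, with quadratic variation $2\int f_s^2\,d\tau$. A supercaloric function becomes a local supermartingale.

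For a continuous local martingale, three events agree almost surely: it is bounded on one side, it converges, and its quadratic variation is finite [17, Chapter V]. In particular, $x$ converges exactly when $\int\cos^2\theta\,d\tau<\infty$.

The following terms will be used.

- A **tip** is a point with horizontal tangent. A **sheet** is the part of the curve between two consecutive tips.
- A **spine** of sign $\sigma$ on an arc is a continuous path $\xi(t)\in(a(t),b(t))$, $t\le t_0$, along which $\sigma\theta>0$, such that $\theta\to\sigma\pi/2$ and $\xi$ has a finite limit as $t\to-\infty$. Spines of opposite signs never meet.
- A **chain** is a finite ordered sequence of spines on one arc with alternating signs.
- Two points of an arc, read from left to right, form an **inward pair** if the signs of $\theta$ are $-,+$ on the upper arc, or $+,-$ on the lower arc.

**Lemma 6.2.** *Through every inward pair there pass two spines.*

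**Proof.** Start independent Brownian motions at the two points, and stop each at a tip or an end. Each stopped angle is a bounded martingale of fixed sign and non-zero mean, which vanishes at a tip. So with positive probability neither motion reaches a tip.

On this event the motions never meet, because their angles have opposite signs. Neither reaches an end: one end has the wrong sign, and the other lies beyond the second motion.

The difference of their $x$-coordinates is a local martingale, and it is positive on this event. Its quadratic variation $2\int(\cos^2\theta+\cos^2\theta')\,d\tau$ is therefore finite. So both $x$-coordinates converge, and the limiting angles are vertical. ∎

Consequently, many sign changes of $\theta$ on an arc at one time produce a long chain. If the sign changes lie on one side of a given spine, then so does the chain, after at most one member is discarded.

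**Lemma 6.3.** *Between spines $\xi<\xi'$ of signs $-,+$ on one arc there is a continuous path $p(t)$ with $u(p(t),t)\le-c|t|$ for $t\ll0$, where $c>0$. For the signs $+,-$ there is one with $u\ge c|t|$. An end with a finite limit may take the place of a spine.*

**Proof.** Choose an increasing affine function $\tilde\Theta$ with $|\tilde\Theta|<\pi/2$ on a compact interval containing both spines, and let $g'=\tan\tilde\Theta$. For $t\ll0$ the caloric function $\theta-\tilde\Theta(x)$ is negative along $\xi$ and positive along $\xi'$. Follow backward one of its sign changes from $-$ to $+$. Along this path $(u-g)_x=0$, so
$$\frac{d}{dt}(u-g)=\theta_x\ge\tilde\Theta'>0.$$
Integration gives the claim. The other cases are the same. ∎

**Lemma 6.4.** *Let $\gamma_t\subset\Gamma_t$, $t\le t_0$, be a continuous family of subarcs with $\sup_{\gamma_t}|x-x_*|\to0$ as $t\to-\infty$. Suppose that $|x-x_*|\le Ce^{-cy+c^2t}$ at the endpoints. Then the area enclosed between $\gamma_t\cap\{y\ge0\}$ and the $x$-axis tends to zero.*

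**Proof.** By the maximum principle, the bound at the endpoints holds on all of $\gamma_t$. Integrate it over $y\ge0$. ∎

**Lemma 6.5.** (a) *No four members of a chain have the same limit.*

(b) *For every compact $J\subset I$, the number of members of a chain with limits in $J$ is bounded.*

**Proof.** (a) Otherwise four consecutive members have the same limit. After a reflection their signs are $-,+,-,+$. Lemma 6.3 gives paths $p<q$ along which $u\le-c|t|$, with $u>0$ somewhere between them. The area $\int_p^q\max\{u,0\}\,dx$ is positive. It is non-increasing in $t$, because $u_t=\theta_x$. By Lemma 6.4 it tends to zero as $t\to-\infty$, a contradiction.

(b) Let $J'\subset I$ be a compact neighborhood of $J$. By Lemma 6.3, $n$ such members produce $n-2$ disjoint crossings of $J'\times[-1,1]$ from bottom to top at early times. The local length bound therefore bounds $n$. ∎

**Lemma 6.6.** *Let $\gamma_t$, $t\le t_0$, be a continuous family of subarcs on which $x$ is bounded below and $|\theta-\theta_0|\le\pi/2$, where $\theta_0\in\pi/2+\pi\mathbb Z$. Let $\Phi>0$ be supercaloric. If $|\theta-\theta_0|\le\Phi$ at the endpoints, then the same holds on $\gamma_t$.*

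**Proof.** Run Brownian motion until it reaches an endpoint. The stopped angle is a bounded martingale, so it converges. If the motion is never stopped, then $x$ converges, so $\int\cos^2\theta\,d\tau<\infty$ and $\theta\to\theta_0$. Hence, at the starting point,
$$|\theta-\theta_0|\le\mathbb E[\Phi\text{ at the stopping time};\ \text{stopped}]\le\Phi.\qquad∎$$

A continuous family of sheets is **long** if $x$ is bounded on it and, for some $c>0$ and all $t\ll0$, its two tips have heights at least $c|t|$ and at most $-c|t|$.

**Lemma 6.7.** (a) *A long sheet crosses the $x$-axis at a point which converges as $t\to-\infty$, and the tangent there becomes vertical. Both errors are $O(e^{c^2t})$.*

(b) *Two adjacent long sheets have different limit points. On the subarc joining their crossing points, $\theta-\tilde\Theta(x)=O(e^{c^2t})$. Here $\tilde\Theta$ is the affine function which takes the limiting angles at the limit points.*

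**Proof.** (a) Apply Lemma 6.6 with $\Phi=\pi e^{c^2t}\cosh cy$. Writing the sheet as $x=v(y,t)$, one gets $v_y=O(e^{c^2t})$ for $|y|\le1$. Since $v_t=(\arctan v_y)_y$, the time derivative of $\int_0^1v\,dy$ is $O(e^{c^2t})$ as well.

(b) Let $\gamma_t$ be the subarc, say above the axis. Brownian motion on $\gamma_t$ reaches an endpoint almost surely. Otherwise $x$ and $y$ would both converge, although their quadratic variations add up to $2\tau$. So a bounded caloric function on $\gamma_t$ is bounded by its earlier values at the endpoints.

Suppose that both limits equal $x_*$. Applying this principle to $x-x_*$ verifies the hypotheses of Lemma 6.4. So the area under $\gamma_t$ tends to zero. This is impossible, because its time derivative tends to $-\pi$. Hence the limits differ, and the same principle applies to $\theta-\tilde\Theta(x)$. ∎

Call $x\in I$ a **peg** of sign $\sigma$ of an arc if $U(x,t)-\sigma\pi t/2$ stays bounded as $t\to-\infty$. Equivalently, $\pi/2-\sigma\theta(x,\cdot)$ is integrable near $-\infty$. Given finitely many pegs, there are thus arbitrarily early times at which $\theta$ has the corresponding sign at all of them.

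**Lemma 6.8.** *Let $\xi<\xi'$ be spines through an inward pair, with limits in $I$. For $t\ll0$ the number of tips between them is constant, and the sheets lying entirely between them are long. Let $x_1<\dots<x_n$ be the limit points of these sheets. Then $U-R\to0$ uniformly on $[x_2,x_{n-1}]$, where $R=t\Theta+\rho$ is built from these points as in Section 2, with suitable constants. In particular, the pegs in this interval are exactly the points $x_i$.*

**Proof.** If the number of tips were unbounded, there would be arbitrarily long chains between $\xi$ and $\xi'$, contrary to Lemma 6.5(b). By Sturm's theorem it is eventually constant, and the tips are then simple zeros of $\theta$.

The sheets, including those of $\xi$ and $\xi'$, can be grouped into inward pairs. So each contains a spine, and by Lemma 6.3 the intermediate ones are long.

Lemma 6.7 shows that $U_t-\Theta=\theta-\Theta$ is exponentially small on $[x_2,x_{n-1}]$. Hence $U-t\Theta$ converges uniformly to a continuous function $\rho$. Away from the points $x_i$ one has $U_{xx}=\tan\theta\to\tan\Theta$ locally uniformly, so $\rho''=\tan\Theta$. ∎

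**Lemma 6.9.** *If $x<x'$ are pegs of one arc whose signs are those of an inward pair, then they are pegs of the other arc, with the same signs.*

**Proof.** Let the first arc be the upper one. Since $u^-<u^+$,
$$\big(U^-(x',t)-\pi t/2\big)-\big(U^-(x,t)+\pi t/2\big)\le U^+(x',t)-U^+(x,t)-\pi t=O(1).$$
By (3), as $t\to-\infty$ the first bracket is bounded below and the second is bounded above. So both are bounded. ∎

**Proof of Theorem 6.1.**

*Step 1: both arcs carry long chains.* If the number of tips were bounded, every $\Gamma_t$ would consist of boundedly many pieces monotone in both $x$ and $y$. The entropy would then be finite.

So one arc carries arbitrarily long chains. By Lemma 6.5(a), all but six members of a chain have limits in $I$. By Lemmas 6.8 and 6.9, both arcs have arbitrarily many alternating pegs. Hence both carry arbitrarily long chains with limits in $I$.

On the upper arc fix such a chain with six members, beginning with a spine $\xi^+$ of sign $-$. On the lower arc fix one beginning with a spine $\xi^-$ of sign $+$.

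*Step 2: on each arc, the number of tips to the right of $\xi^\pm$ is unbounded.* Suppose first that this holds on one arc. By Lemma 6.5, that arc carries arbitrarily long chains with limits in $(X,r)$, for every $X<r$. By Lemmas 6.8 and 6.9, the other arc has arbitrarily many alternating pegs in $(X,r)$. So the claim holds on both arcs.

It remains to exclude the case that both numbers are bounded. In that case they are eventually constant. To the right of $\xi^\pm$, every sheet except the one through the right end belongs to an inward pair, and so contains a spine.

Let $p^\pm(t)$ be the next-to-last tip on each arc. Both stay bounded, and by Lemma 6.3
$$u^+(p^+,t)\le-c|t|,\qquad u^-(p^-,t)\ge c|t|.$$
Since $u^-<u^+$, they never coincide. After a reflection in the $x$-axis, $p^-<p^+$. The last tip $q$ of the lower arc minimizes $u^-$ on $[p^-,b]$, so $u^-(q,t)\le-c|t|$.

Apply Lemma 6.6 to the lower arc between $q$ and the right end, with $\Phi=\frac\pi2e^{-cy+c^2t}$. It shows that the portion with $y\ge-c|t|/2$ has horizontal extent $O(e^{c^2t/2})$. If this portion is non-empty, it contains the right end. Also $u^-$ decreases on $[p^-,q]$. Therefore, for every $X<r$ and $t\ll0$,
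$$u^-(x,t)\le-c|t|/2\qquad\text{for }p^+(t)\le x\le X.\tag{7}$$

If $r=\infty$, integrate (7) over a fixed interval of length greater than $2\pi/c$. The result contradicts $|U_t^-|<\pi/2$.

If $r<\infty$, the right end may be used in Lemma 6.3, so the last tip of the upper arc has height at least $c'|t|$. Hence the sheet through the right end is long, as are the three preceding sheets of the upper arc. Let $x'<x''$ be the limit points of the two sheets immediately before it.

By Lemma 6.7(b), $x''<r$, the points $x',x''$ are pegs of the upper arc with signs $-,+$, and $p^+$ converges to their midpoint. Lemma 6.9 gives $U^-(x'',t)=\pi t/2+O(1)$. For $x''<X<r$, (3) gives $U^-(X,t)\ge\pi t/2-O(1)$. So $\int_{x''}^Xu^-\,dx$ is bounded below, contradicting (7).

*Step 3: conclusion.* By Step 2, its mirror image and Lemma 6.5, each arc carries arbitrarily long chains with limits in $I$ on either side of any compact $J\subset I$. Take an inward pair of spines, one from the far side of each of two such chains. Lemma 6.8 then applies on an interval containing $J$.

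So the pegs of each arc form a locally finite alternating sequence which accumulates at $\ell$ and at $r$, and $U^\pm-R^\pm\to0$ locally uniformly for suitable constants $c_j^\pm$. Every peg belongs to an inward pair, so by Lemma 6.9 the two sequences coincide. Finally, $G_j=\lim_{t\to-\infty}W(x_j,t)$ is non-decreasing in $j$, because $W$ increases in $x$. ∎

## 7. Appendix

**Lemma 7.1.** *Let $\alpha^k_t$, $-n_k\le t<0$, be vertically convex flows with $n_k\to\infty$. Suppose that, for each $t<0$, the curves $\alpha_t^k$ with large $k$ lie in a bounded set and have bounded length. Then a subsequence converges smoothly to an ancient vertically convex flow.*

**Proof.** Fix $t_0<-3$. Length decreases at the rate $\int\kappa^2ds$, so there are times in $[t_0,t_0+1]$ at which $\int\kappa^2ds\le C$. For $t\le-1$ the lengths are bounded below by the isoperimetric inequality. Interpolation then gives
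$$\frac d{dt}\int\kappa^2\,ds=\int(\kappa^4-2\kappa_s^2)\,ds\le C\Big(1+\int\kappa^2\,ds\Big)^3.$$
So the bound persists for a definite time, during which the curves are uniformly $C^{1,1/2}$. By interior estimates, a subsequence converges smoothly on a short time interval to a closed immersed solution.

On the limit, $x_s$ has at most two sign changes. By Sturm's theorem the limit consists of two graphs $u^+\ge u^-$, and the area between them is $2\pi|t|$. The strong maximum principle gives $u^+>u^-$ in the interior, so the limit is embedded.

By [10], [11] it continues smoothly up to time $0$. Continuous dependence on the initial curve extends the convergence up to that time. A diagonal argument as $t_0\to-\infty$ completes the proof. ∎
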